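\documentclass[11pt]{article}

\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\renewcommand{\qed}{\hfill$\rule{6pt}{6pt}$}
\renewenvironment{proof}{\noindent{\bf Proof:}}{\qed\medskip}
\newenvironment{proofof}[1]{\noindent{\bf Proof of #1:}}{\qed\medskip}
\numberwithin{equation}{section}

\newcommand{\dyck}{\mbox{\textsc{Dyck}}}
\newcommand{\set}[1]{\left\{ #1 \right\}}
\newcommand{\ket}[1]{| #1 \rangle}
\newcommand{\Order}{\mathrm{O}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\acc}{\mathrm{acc}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lb}{\mathsf{b}}
\newcommand{\lc}{\mathsf{c}}
\newcommand{\lm}{\mathsf{m}}
\newcommand{\lr}{\mathsf{r}}
\newcommand{\lt}{\mathsf{t}}
\newcommand{\lz}{\mathsf{z}}
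\newcommand{\cM}{\mathcal{M}}
\newcommand{\cW}{\mathcal{W}}

\title{{\bf Validating well-parenthesized expressions in constant space:
undecidability and quantum advantage}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that no algorithm can decide, given a document type definition
(DTD), whether well-formed XML documents can be checked against it by a
streaming algorithm with constant space. This settles a problem posed by
Segoufin and Vianu (2002). It follows that one cannot decide whether a
given visibly pushdown language is the intersection of $\dyck(2)$ with a
regular language. We associate a DTD with every finite group presentation
and every word over its generators, and prove that constant space suffices
precisely when the word survives in some finite quotient of the group. When
the word does not survive, the space is unbounded even for non-uniform,
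bounded-error quantum algorithms that make any constant number of passes in
either direction.

The same construction shows that quantum memory can help with validation.
We give DTDs with $\Order(m)$ labels for which one qubit and
$\Order(\log m)$ bits suffice, while randomized algorithms need $m$ bits.
We also give two regular tree languages that a finite automaton with a
single qubit tells apart with small error, and that no randomized algorithm
tells apart with constant space and a constant number of passes.
\end{abstract}

\section{Introduction}
\label{sec-introduction}

A streaming algorithm sees its input one symbol at a time and retains only
a small summary of what it has read. Much of the data processed in this way
is a tree, written out as an expression with several types of parenthesis.
XML documents are the standard example. The space needed to check that such
an expression is well-parenthesized is by now well understood. For the
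language $\dyck(2)$ of expressions over two types of parenthesis, Magniez,
Mathieu, and Nayak~\cite{MagniezMN14} gave a one-pass algorithm with space
$\Order(\sqrt{n \log n}\,)$. Jain and Nayak~\cite{JainN14} and Chakrabarti,
Cormode, Kondapally, and McGregor~\cite{ChakrabartiCKM13} showed that any
constant number of forward passes requires space $\Omega(\sqrt{n}\,)$, and
Nayak and Touchette~\cite{NayakT17} extended this bound to quantum
algorithms.

Two broader questions motivate the work of Jain and Nayak. One is to
determine which context-free properties of a stream can be checked in small
space. The other is whether quantum memory helps with natural tasks of this
kind. We study both questions for the task that usually follows the check
on parentheses, namely \emph{validation\/}. Here the input is known to be a
well-parenthesized expression, and we ask whether the tree it describes
conforms to a fixed schema. The basic kind of schema is a \emph{document
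type definition\/} (DTD). It specifies, for every label, a regular language
to which the sequence of children of a node with that label must belong.

Knowing that the input is well-parenthesized can make a stack unnecessary.
Write $a$ and $\overline{a}$ for the opening and closing parentheses of
type $a$, and $\epsilon$ for the empty string. The DTD
$a \to a \mid \epsilon$ defines the non-regular language
$\set{a^n \overline{a}^n : n \ge 1}$. Yet a finite automaton can validate
it, by checking that the factor $\overline{a}a$ never occurs. On the other
hand, the DTD $a \to bab \mid cac \mid \epsilon$, in which $b$ and $c$ are
leaves, forces an automaton to compare two arbitrarily long strings.
Segoufin and Vianu~\cite{SegoufinV02} asked in 2002 for an effective
characterization of the DTDs that can be validated by a finite automaton.
The question is known as the \emph{weak validation\/} problem, and to our
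knowledge it has remained open (see, e.g., Ref.~\cite{BarloyMP21}). We show
that there is no such characterization, in any of the usual models of
streaming computation.

\begin{theorem}
\label{thm-1}
It is undecidable whether a given DTD can be validated by a finite
automaton. It is also undecidable whether a given DTD can be validated by a
bounded-error randomized, or quantum, streaming algorithm with constant
space and a constant number of passes, whether the passes are
unidirectional or bidirectional.
\end{theorem}

The precise statement is Corollary~\ref{cor-undecidable}. It also shows
that when a validating automaton exists, no computable function of the DTD
bounds its size. For arbitrary regular tree languages two labels are
enough: it is undecidable whether a visibly pushdown
language~\cite{AlurM04} is the intersection of $\dyck(2)$ with a regular
language (Corollary~\ref{cor-dyck}).

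Several cases of the problem were known to be decidable. Segoufin and
Vianu~\cite{SegoufinV02} settled the case of \emph{fully recursive\/} DTDs.
B\'ar\'any, L\"oding, and Serre~\cite{BaranyLS06} gave a decision procedure
for the variant in which a closing parenthesis need not have the type of
its partner. This covers $\dyck(1)$, so the number two in
Corollary~\ref{cor-dyck} is optimal. Barloy, Murlak, and
Paperman~\cite{BarloyMP21} treated languages defined by conditions on
root-to-leaf paths. In the other direction,
Kopczy\'nski~\cite{Kopczynski16} proved that it is undecidable whether two
arbitrary visibly pushdown languages are separated by a regular language.
His result does not cover weak validation, in which the two languages
together must exhaust all documents. Validation with space that grows with
the input was studied by Konrad and Magniez~\cite{KonradM13}.

The work closest to ours is due to Segoufin and
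Sirangelo~\cite{SegoufinS07}. They introduced a class of \emph{local\/}
automata that multiply elements of a finite group as they read a document,
and they characterized the DTDs that these automata validate through a word
problem for finite groups. They left open whether this word problem is
decidable for the instances that arise from DTDs, and whether general
automata can do more than local ones. The automata in our upper bounds are
based on their idea. Our contribution is a family of DTDs that encodes
\emph{every\/} instance of the word problem, together with a proof that for
this family \emph{every\/} constant-space algorithm gives rise to a group.
Theorem~\ref{thm-1} then follows from the undecidability of the word
problem for finite groups, due to Slobodskoi~\cite{Slobodskoi81}.

The intuition is as follows. In our DTDs, every constraint but one can be
checked by looking at pairs of adjacent parentheses. The exception concerns
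the label of the second of the three children of the root. An algorithm
with constant space cannot recognize this child, since the same labels
occur in the same patterns deep inside the tree. It can only let each
pattern act on its memory, and arrange for the actions to cancel within
every subtree below the root. We choose the rules of the DTD so that this
cancellation forces the actions to obey the relations of a prescribed
group. The two possible labels of the second child then differ in their
effect by a prescribed element $w$ of the group, so the algorithm succeeds
only if $w$ acts non-trivially. To make this rigorous, we pad the input
until all irreversible effects on the memory have died out. What remains is
a compact group of matrices.

This group is finite for a classical algorithm, but may be continuous for a
quantum one. The difference leads to savings in space.

\begin{theorem}
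\label{thm-2}
For every $m \ge 1$ there is a DTD with $\Order(m)$ labels that can be
validated in one pass, without error, using one qubit and $\Order(\log m)$
classical bits. Every bounded-error randomized algorithm that validates it
with a constant number of passes uses at least $m$ bits.
\end{theorem}

If the input is promised to conform to one of two schemas, the saving can
be unbounded.

\begin{theorem}
\label{thm-3}
For every $\eps > 0$ there are two disjoint regular tree languages that are
separated with error at most $\eps$ by a one-pass finite automaton with one
qubit, but not by any bounded-error randomized algorithm with constant
space and a constant number of passes.
\end{theorem}

Theorem~\ref{thm-2} carries over to DTDs the succinctness of quantum
automata that count by rotating a qubit~\cite{AmbainisF98,AmbainisY12}.
Quantum automata were also known to solve promise problems that randomized
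automata cannot~\cite{GainutdinovaY18}, with promises tailored to an
irrational rotation. In Theorem~\ref{thm-3}, both sides of the promise are
described by finite tree automata. The classical lower bound rests on a
theorem of Nikolov and Segal~\cite{NikolovS12} about commutators in finite
groups. We use it in the way that Nikolov, Schneider, and
Thom~\cite{NikolovST18} did to show that finite groups cannot approximate
$\mathrm{SO}(3)$.

All three theorems concern the boundary between bounded and unbounded
space. Each problem we construct can be solved deterministically with
$\Order(\log n)$ bits on inputs of length $n$. In particular, we do not
obtain separations that are exponential as a function of $n$, such as those
known for other streaming problems~\cite{LeGall09,GavinskyKKRW08}.

\section{Schemas from group presentations}
\label{sec-schemas}

We collect the facts about groups that we need in
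Section~\ref{sec-groups}, and define validation in
Section~\ref{sec-model}. In Section~\ref{sec-frame} we construct our DTDs
and show how a finite quotient of a group yields a validating automaton.

\subsection{Group theory basics}
\label{sec-groups}

An element $w$ of a group $\Gamma$ \emph{survives in a finite quotient\/}
if some homomorphism from $\Gamma$ to a finite group maps $w$ to an element
other than the identity. A group is \emph{residually finite\/} if all its
elements other than the identity survive. We write $\Sym(d)$ for the
symmetric group on $d$ points.

Our source of undecidability is the following result. (See also Section~2
of Ref.~\cite{BridsonW15}.)

\begin{proposition}[Slobodskoi~\cite{Slobodskoi81}]
\label{fact-slobodskoi}
There is no algorithm that decides, given a finite presentation of a group
and a word over its generators, whether the word survives in a finite
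quotient.
\end{proposition}

We use two standard properties of compact semigroups; see, e.g.,
Ref.~\cite{Numakura52}.

\begin{proposition}
\label{fact-compact}
Let $\mathcal{S}$ be a non-empty compact set of complex square matrices
that is closed under multiplication. Then $\mathcal{S}$ contains an
idempotent. If all the matrices in $\mathcal{S}$ are invertible, then
$\mathcal{S}$ is a group.
\end{proposition}

A quotient of a compact matrix group by a closed normal subgroup is a
compact Lie group, and so has a faithful finite-dimensional
representation~\cite[Section~III.4]{BroeckerD85}. Finitely generated groups
of complex matrices are residually finite, by a theorem of
Malcev~\cite{Malcev40}. Together, these give us:

\begin{proposition}
\label{fact-malcev}
Let $G$ be a compact group of complex matrices, and let $N$ be a closed
normal subgroup. Every finitely generated subgroup of $G/N$ is residually
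finite.
\end{proposition}

It is convenient to work with relations of length three.

\begin{definition}[Triangular presentation]
A \emph{triangular presentation\/} is a pair $(S,T)$. The set $S$ is
finite, and is equipped with an involution $s \mapsto s^{-1}$ and a
distinguished letter $1 = 1^{-1}$. The set $T \subseteq S^3$ contains the
triples
\begin{equation}
\label{eqn-basic}
(s, s^{-1}, 1), \qquad (s, 1, s^{-1}), \qquad (1, s, s^{-1})
\end{equation}
for every $s \in S$. The group presented by $(S,T)$ is generated by $S$,
subject to the relations that the letter $1$ is the identity and that
$\tau_1 \tau_2 \tau_3 = 1$ for every $\tau \in T$.
\end{definition}

\begin{proposition}
\label{fact-triangular}
Given a finite presentation of a group and a non-empty word $w$, we can
compute a triangular presentation of the same group in which $w$ and the
original generators are represented by letters other than $1$.
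\end{proposition}
\begin{proof}
Let $P$ consist of the generators, their inverses, and the non-empty
prefixes of $w$ and of the relators. Introduce a letter $[u]$ and a formal
inverse $[u]^{-1}$ for every word $u \in P$. Besides the triples in
Eq.~(\ref{eqn-basic}), include $([x],[x^{-1}],1)$ for every generator $x$,
and $([u],1,1)$ for every relator $u$. Also include $([u],[x],[ux]^{-1})$
whenever $u, ux \in P$ and $x$ is a generator or the inverse of one. These
triples define each $[u]$ as the product of the letters of $u$, and then
impose the original relations.
\end{proof}

\subsection{Documents and streaming algorithms}
\label{sec-model}

Let $\Sigma$ be a finite set of \emph{labels\/}. Each label $a$ has an
opening \emph{tag\/} $a$ and a closing tag $\overline{a}$. We denote the
set of well-parenthesized expressions over these tags by $\dyck(\Sigma)$. A
\emph{document\/} is an expression of the form $a \, x \, \overline{a}$
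with $x \in \dyck(\Sigma)$. We identify it with the ordered labelled tree
that it describes.

A DTD consists of a root label and, for every $a \in \Sigma$, a regular
language over $\Sigma$, which we call the \emph{rule\/} for $a$. A document
is \emph{valid\/} if its root carries the root label and, at every node,
the labels of the children form a word in the rule for the label of that
node. More generally, a \emph{regular tree language\/} is a set of
documents recognized by a finite tree automaton.

\begin{definition}[Streaming algorithm]
A \emph{quantum streaming algorithm\/} with $p$ passes and $d \ge 2$ states
has a register of dimension $d$, which is initialized to the first basis
state.
\begin{enumerate}
\item It makes $p$ passes over the input. The direction of each pass,
forward or backward, is fixed in advance.
\item On reading a tag, it applies a quantum channel to the register. The
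channel may depend on the tag, its position, the pass, and the length of
the input.
\item At the end, it measures the register in the standard basis, and
accepts if it finds the first basis state.
\end{enumerate}
Its \emph{space\/} is $\log_2 d$. A \emph{randomized\/} streaming algorithm
is defined in the same way, with a classical register and stochastic maps.
\end{definition}

Other initial states and final measurements may be absorbed into the first
and last channels. The register includes any classical control, and any
random bits that the algorithm wishes to reuse. We speak of constant space
and a constant number of passes when $d$ and $p$ do not depend on the
input length. The definition allows non-uniform algorithms, which only
strengthens the lower bounds. The algorithms in our upper bounds are finite
automata.

An algorithm \emph{separates\/} two sets of documents $L_0, L_1$ if it
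accepts every document in $L_0$ with probability at most $1/3$, and every
document in $L_1$ with probability at least $2/3$. (Our proofs work for any
constant error below $1/2$.) It \emph{validates\/} a DTD if it separates
the invalid documents from the valid ones. Nothing is required of it on
inputs that are not documents.

\subsection{The schema of a presentation}
\label{sec-frame}

Fix a triangular presentation $(S,T)$ of a group $\Gamma$, and a set
$A \subseteq S$ that contains the letter $1$. We define a DTD, which we
call a \emph{frame\/}. Its root label is $\lr$, and its other labels are of
two kinds.
\begin{itemize}
\item The \emph{boxes\/} are $\lb_0, \lb_1, \lb_2, \lz$, and $\lt_\tau$ for
$\tau \in T$. We set $\lb_3 = \lb_0$, and abbreviate
$\lt_{(s^{-1},s,1)}$ as $\lm_s$.
\item The \emph{cells\/} are $\lc_0$, and $\lc_{i,s}$ for
$i \in \set{1,2,3}$ and $s \in S$.
\end{itemize}
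A frame comes in two variants. In the \emph{flat\/} frame the cells are the
ones just listed, so $\lr$ occurs only at the root. In the \emph{nested\/}
frame, $\lr$ counts as a cell as well. The nested frame is used only for
Theorem~\ref{thm-3}. The rules are
\begin{align*}
v \quad & \to \quad \text{any sequence of cells}
    && \text{for every box } v, \\
\lc_{i,s} \quad & \to \quad \lb_j \; \lt_\tau
    && \text{for } j \in \set{i-1,i} \text{ and } \tau \in T
       \text{ with } \tau_i = s, \\
\lc_0 \quad & \to \quad \lb_0 \; \lm_s \; \lz
    && \text{for } s \in A, \\
\lr \quad & \to \quad \lb_1 \; \lm_s \; \lz
    && \text{for } s \in A.
\end{align*}
If a node labelled $\lr$ has $\lm_s$ as its second child, we say that it
has \emph{charge\/} $s$.

\begin{definition}
For a letter $w \in S$ other than $1$, the DTD $D(S,T,w)$ is the flat frame
with $A = \set{1,w}$, with the rule for the root restricted to
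$\lr \to \lb_1 \, \lm_1 \, \lz$.
\end{definition}

So the valid documents of $D(S,T,w)$ are the documents of the flat frame
whose root has charge $1$. Conformance to the frame itself is a local
property.

\begin{lemma}
\label{lem-local}
An expression in $\dyck(\Sigma)$ is a valid document of the flat frame if
and only if it begins with $\lr$, and every pair of adjacent tags in it
occurs in some valid document of the flat frame.
\end{lemma}
\begin{proof}
Necessity is clear. Suppose the condition holds. No tag may follow
$\overline{\lr}$, so the expression is a single tree with root $\lr$. The
adjacent pairs of tags record which nodes are leaves, the first and last
child of every other node, and all pairs of consecutive siblings. The
permitted pairs of consecutive siblings are two cells, or
$(\lb_j, \lt_\tau)$, or $(\lm_s, \lz)$ with $s \in A$.

The first child of a box, if there is one, is a cell. Hence all its
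children are cells. A node labelled $\lc_{i,s}$ is not a leaf, its first
child is $\lb_{i-1}$ or $\lb_i$, and its last child is some $\lt_\tau$ with
$\tau_i = s$. The permitted pairs leave no room for a child between these
two. A node labelled $\lc_0$ or $\lr$ is not a leaf either. Its first child
is $\lb_0$ or $\lb_1$, respectively, and its last child is $\lz$. The only
way to join them is through a single child $\lm_s$ with $s \in A$.
\end{proof}

We now describe the documents of a frame, flat or nested, as words over a
more convenient alphabet. Consider a node whose label $c$ is a cell or
$\lr$, and whose children are the boxes $v_1, \dotsc, v_k$, where $k$ is
$2$ or $3$. Its subtree is written as
\begin{equation}
\label{eqn-shape}
y_0 \; x_1 \; y_1 \; x_2 \; \dotsb \; x_k \; y_k \enspace,
\end{equation}
where $x_j$ is the content of the box $v_j$, and
\[
y_0 = c \, v_1 \enspace, \qquad
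y_j = \overline{v_j} \, v_{j+1} \quad (0 < j < k) \enspace, \qquad
y_k = \overline{v_k} \, \overline{c} \enspace.
\]
We call each pair of tags $y_j$ a \emph{corner\/}, and the sequence
$(y_0, \dotsc, y_k)$ the \emph{shape\/} of the node. By induction, every
document of the frame is a word over the alphabet of corners. It begins
with $\lr \lb_1$ and ends with $\overline{\lz} \, \overline{\lr}$. The word
between these two corners is its \emph{interior\/}.

A \emph{forest\/} is a possible content of a box, i.e., a sequence of
subtrees that are rooted at cells and obey the rules. A forest is
\emph{plain\/} if all the nodes labelled $\lr$ in it have charge $1$. A
shape is plain if it is the shape of a node in a plain forest. Let $\Delta$
be the set of corners that occur in plain shapes. The following properties
are immediate from the rules.
\begin{enumerate}
\item[(P1)] Plain forests are closed under concatenation. If the shape in
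Eq.~(\ref{eqn-shape}) and the forests $x_j$ are plain, so is the resulting
tree.
\item[(P2)] Every gap between consecutive corners of a document lies
directly inside a box. Inserting a plain forest there gives a document of
the frame, and does not change the charge of any existing node.
\item[(P3)] There are plain forests with $3$ corners and with $4$ corners,
and hence with any number $k \ge 6$ of corners.
\item[(P4)] Every interior is a word over $\Delta$. Indeed, the two middle
corners of a node of charge $s$ are $\overline{\lb_1} \lm_s$ and
$\overline{\lm_s} \lz$. These also occur in shapes of $\lc_{1,s^{-1}}$ and
$\lc_0$, respectively.
\end{enumerate}

The next lemma is the basis of all our algorithms. We extend any map from
corners to a group to words, by multiplying from left to right.

\begin{lemma}
\label{lem-lambda}
There is a map $\lambda$ from corners to $\Gamma$ such that, for every
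document $x$ of the frame, $\lambda(x)$ is a product of conjugates of the
charges in $x$, with one factor for each node labelled $\lr$. If all these
nodes other than the root have charge $1$, then $\lambda(x)$ equals the
charge of the root.
\end{lemma}
\begin{proof}
For $\tau \in T$ and $0 \le j \le 3$, let
$p_j(\tau) = \tau_{j+1} \dotsb \tau_3 \in \Gamma$. Then
$p_0(\tau) = p_3(\tau) = 1$, and $p_{i-1}(\tau) = \tau_i \, p_i(\tau)$. Set
\[
\lambda(\overline{\lb_j} \, \lt_\tau) = p_j(\tau) \enspace, \qquad
\lambda(\lc_{i,s} \, \lb_i) = s \enspace, \qquad
\lambda(\overline{\lt_\tau} \, \overline{\lc_{i,s}})
    = p_{i-1}(\tau)^{-1} \enspace,
\]
and let $\lambda$ be $1$ on all other corners. The product over a shape of
$\lc_{i,s}$ is either $p_{i-1}(\tau) \, p_{i-1}(\tau)^{-1}$ or
$s \, p_i(\tau) \, p_{i-1}(\tau)^{-1}$. Both equal $1$, as $\tau_i = s$.
The product over a shape of $\lc_0$ is $p_0(s^{-1},s,1) = 1$. The product
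over the shape of a node of charge $s$ is $p_1(s^{-1},s,1) = s$.

For the tree in Eq.~(\ref{eqn-shape}), let
$P_j = \lambda(y_0 \dotsb y_{j-1})$. The value of $\lambda$ on the tree is
\[
\bigl( P_1 \, \lambda(x_1) \, P_1^{-1} \bigr) \dotsb
\bigl( P_k \, \lambda(x_k) \, P_k^{-1} \bigr) \cdot
\lambda(y_0 \dotsb y_k) \enspace.
\]
Both claims follow by induction on the tree.
\end{proof}

\begin{corollary}
\label{cor-upper}
If $w$ survives in a finite quotient of $\Gamma$, there is a deterministic
finite automaton that accepts an expression in $\dyck(\Sigma)$ if and only
if it is a valid document of $D(S,T,w)$.
\end{corollary}
\begin{proof}
Let $\sigma$ be a homomorphism from $\Gamma$ to a finite group, with
$\sigma(w) \ne 1$. The automaton remembers the previous tag, and checks the
condition in Lemma~\ref{lem-local}. It also groups the tags into pairs $y$,
and maintains the product of the elements $\sigma(\lambda(y))$. If the
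check succeeds, the final product is $1$ when the root has charge $1$, and
is $\sigma(w)$ when it has charge $w$.
\end{proof}

\section{The connection with finite groups}
\label{sec-connection}

We now show that the automaton in Corollary~\ref{cor-upper} is, in effect,
the only way to validate $D(S,T,w)$ in constant space.

\begin{theorem}
\label{thm-main}
Let $(S,T)$ be a triangular presentation of $\Gamma$, and let $w \in S$ be
a letter other than $1$. The following are equivalent.
\begin{enumerate}
\item The element $w$ survives in a finite quotient of $\Gamma$.
\item A deterministic finite automaton validates $D(S,T,w)$.
\item A quantum streaming algorithm with constant space and a constant
number of passes validates $D(S,T,w)$.
\end{enumerate}
\end{theorem}
\begin{proof}
Corollary~\ref{cor-upper} shows that the first statement implies the
second, and the third is weaker than the second. We derive the first from
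the third in two steps. We state these for both variants of the frame, as
we use them again in Section~\ref{sec-quantum}.

A \emph{weighting\/} is a map $\mu$ from $\Delta$ to a group $Q$, such that
$\mu(\Delta)$ generates $Q$ and $\mu(y_0 \dotsb y_k) = 1$ for every plain
shape $(y_0, \dotsc, y_k)$. We refer to $\mu(x)$ as the \emph{weight\/} of
the word $x$. The first step extracts a weighting from an algorithm.

\begin{lemma}
\label{lem-extract}
Let $L_0, L_1$ be sets of documents of a frame, each closed under the
insertion of plain forests between consecutive corners. Suppose that a
streaming algorithm with $p$ passes and $d$ states separates them. Then
there is a weighting $\mu : \Delta \to Q$ with the following properties.
\begin{enumerate}
\item The interior of a document in $L_0$ never has the same weight as the
interior of a document in $L_1$.
\item The group $Q$ is residually finite.
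\item If the algorithm is randomized, $Q$ is a quotient of a subgroup of
$\Sym(d)^p$. In particular, it is finite.
\end{enumerate}
\end{lemma}

The second step finds an image of $\Gamma$ inside any weighting. For
$s \in A$, let
\[
\rho_s \quad = \quad \mu(\overline{\lb_1} \, \lm_s) \;
                     \mu(\overline{\lm_s} \, \lz) \enspace.
\]
This is the weight of the interior of the document whose root has charge
$s$ and three empty boxes.

\begin{lemma}
\label{lem-hom}
For every weighting $\mu : \Delta \to Q$ there is a homomorphism
$h : \Gamma \to Q$ such that $\rho_s = h(s) \, \rho_1$ for all $s \in A$.
\end{lemma}

Both lemmata are proved later in this section. To apply them, let $L_0$ and
$L_1$ consist of the documents of the flat frame with root charge $w$ and
$1$, respectively. By~(P2), they are closed under insertion. An algorithm
that validates $D(S,T,w)$ separates them. Lemma~\ref{lem-extract} gives a
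weighting with $\rho_w \ne \rho_1$, and Lemma~\ref{lem-hom} then gives a
homomorphism with $h(w) \ne 1$. As $Q$ is residually finite, $w$ survives
in a finite quotient.
\end{proof}

We turn to the main step, in which a group is recovered from an algorithm
that need not be reversible, or even uniform.

\medskip

\begin{proofof}{Lemma~\ref{lem-extract}}
We first express all the passes as one product of matrices. Represent the
channels on the register (or the stochastic maps, for a randomized
algorithm) by matrices. Let these act on row vectors in a forward pass, and
on column vectors in a backward pass. Let $\cM$ be the set of
block-diagonal matrices with $p$ blocks, in which the $k$th block
represents a channel in the convention for the $k$th pass. This set is
compact, contains the identity, and is closed under multiplication.

Given the length of the input, a segment at a given position determines a
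matrix in $\cM$. Its $k$th block is the channel that the algorithm applies
while it reads the segment in the $k$th pass. With our conventions, the
matrix of the whole input is the product of the matrices of its segments,
from left to right. For $M \in \cM$, let $\acc(M)$ be the probability of
acceptance when the $p$ blocks of $M$ are applied in turn to the initial
state. This is a continuous function of $M$.

The matrix of a segment depends on its position. We remove this dependence
by padding the input with plain forests.

\begin{lemma}
\label{lem-uniform}
There are matrices $X, Y \in \cM$ and a map $\Psi : \Delta \to \cM$ such
that, for $b \in \set{0,1}$ and every document in $L_b$ with interior
$y_1 \dotsb y_\ell$,
\[
\bigl| \, \acc\bigl( X \, \Psi(y_1) \dotsb \Psi(y_\ell) \, Y \bigr) - b \,
\bigr| \quad \le \quad \frac{1}{3} \enspace.
\]
\end{lemma}

Extend $\Psi$ to words by multiplication, and let $\cW \subseteq \cM$ be
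the closure of the set of matrices $\Psi(x)$ of plain forests $x$. We may
think of the elements of $\cW$ as the effects of arbitrarily long padding.
A suitable one discards all the information that padding can destroy. On
the information that remains, every corner acts reversibly.

\begin{lemma}
\label{lem-group}
There is an idempotent $E \in \cW$, and a compact group
$G \subseteq E \cM E$ with identity $E$, such that:
\begin{enumerate}
\item $N = E \, \cW E$ is a closed normal subgroup of $G$;
\item $g(y) = E \, \Psi(y) E$ lies in $G$ for every $y \in \Delta$;
\item $g(y_0) \dotsb g(y_k) \in N$ for every plain shape
$(y_0, \dotsc, y_k)$; and
\item if the algorithm is randomized, $G$ is isomorphic to a subgroup of
$\Sym(d)^p$.
\end{enumerate}
\end{lemma}

We defer the proofs of these two lemmata, and complete the argument. Let
$\mu(y) = g(y) N \in G/N$, and let $Q$ be the subgroup of $G/N$ generated
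by these finitely many cosets. By Lemma~\ref{lem-group}, $\mu$ is a
weighting, and $Q$ has the stated form when the algorithm is randomized.
Restricted to the range of $E$, the group $G$ is a compact group of
invertible matrices. So $Q$ is residually finite by
Proposition~\ref{fact-malcev}.

Let $y_1 \dotsb y_\ell$ be the interior of a document in $L_b$. For any
plain forests $x_0, \dotsc, x_\ell$, the word
$x_0 \, y_1 \, x_1 \dotsb y_\ell \, x_\ell$ is also the interior of a
document in $L_b$. By Lemma~\ref{lem-uniform} and continuity,
\[
\bigl| \, \acc\bigl( X \, M_0 \, \Psi(y_1) \, M_1 \dotsb \Psi(y_\ell) \,
M_\ell \, Y \bigr) - b \, \bigr| \quad \le \quad \frac{1}{3}
\]
for all $M_0, \dotsc, M_\ell \in \cW$. Take $M_1 = \dotsb = M_\ell = E$,
and let $M_0$ range over $N \subseteq \cW$. The product between $X$ and $Y$
is then $M_0 \, g(y_1) \dotsb g(y_\ell)$, which ranges over the entire
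coset $\mu(y_1 \dotsb y_\ell)$. Thus $\acc(XMY)$ is within $1/3$ of $b$ for
every matrix $M$ in this coset. No coset has this property for both $b = 0$
and $b = 1$.
\end{proofof}

We now supply the proofs that were postponed. The first is a Ramsey
argument, of the kind used by Barrington and
Straubing~\cite{BarringtonS95} for branching programs of bounded width.

\medskip

\begin{proofof}{Lemma~\ref{lem-uniform}}
We measure lengths and positions in corners. Using~(P3), fix a plain forest
$f_k$ of length $k$ for each $k \ge 6$. Consider inputs of length $n$. For
multiples $i < j$ of $7$ in the interval $[7, n-7]$, define the following
matrices.
\begin{itemize}
\item For $y \in \Delta$, $\Phi_{i,j}(y)$ is the matrix of the segment
$y \, f_{j-i-1}$ in positions $i+1, \dotsc, j$.
\item $X_i$ is the matrix of the segment $(\lr \lb_1) \, f_{i-1}$ in
positions $1, \dotsc, i$.
\item $Y_j$ is the matrix of the segment
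$f_{n-j-1} \, (\overline{\lz} \, \overline{\lr})$ in positions
$j+1, \dotsc, n$.
\end{itemize}
Fix $m \ge 1$. Partition the compact set $\cM^\Delta$ into finitely many
parts of diameter at most $1/m$, and colour the pair $\set{i,j}$ by the
part that contains $\Phi_{i,j}$. By the Ramsey Theorem, if $n$ is large
enough, there are positions $i_0 < i_1 < \dotsb < i_m$ all of whose pairs
have the same colour. Fix such a length and such positions, and let
\[
X^{(m)} = X_{i_0} \enspace, \qquad
\Psi^{(m)} = \Phi_{i_0,i_1} \enspace, \qquad
Y^{(m)} = Y_{i_m} \enspace.
\]
By compactness, these triples converge to some $(X, \Psi, Y)$ along a
subsequence of values of $m$.

Take a document in $L_b$ with interior $y_1 \dotsb y_\ell$. By~(P4), each
$y_k$ is in $\Delta$. For $m \ge \ell$, we may insert plain forests to
obtain a document in $L_b$, of the length chosen for $m$, whose matrix is
\[
X^{(m)} \; \Phi_{i_0,i_1}(y_1) \dotsb
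\Phi_{i_{\ell-2},i_{\ell-1}}(y_{\ell-1}) \;
\Phi_{i_{\ell-1},i_m}(y_\ell) \; Y^{(m)} \enspace.
\]
The value of $\acc$ on this matrix is within $1/3$ of $b$. The factor for
$y_k$ is within $1/m$ of $\Psi^{(m)}(y_k)$, and $\ell$ is fixed. So along
the subsequence, the product converges to
$X \, \Psi(y_1) \dotsb \Psi(y_\ell) \, Y$.
\end{proofof}

\begin{proofof}{Lemma~\ref{lem-group}}
By~(P1) and continuity, the compact set $\cW$ is closed under
multiplication, and
\begin{equation}
\label{eqn-closed}
\Psi(y_0) \, M_1 \, \Psi(y_1) \dotsb M_k \, \Psi(y_k) \quad \in \quad \cW
\end{equation}
for every plain shape $(y_0, \dotsc, y_k)$ and all
$M_1, \dotsc, M_k \in \cW$. By Proposition~\ref{fact-compact}, $\cW$
contains an idempotent. Let $E$ be one of minimum rank. It is non-zero, as
channels preserve trace.

A matrix in $E \cM E$ is determined by its restriction to the range of $E$.
Let $\delta(M)$ be the absolute value of the determinant of this
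restriction. The function $\delta$ is multiplicative and bounded on
$E \cM E$, so it is at most $1$. Define
\[
U \quad = \quad \set{ M \in E \cM E : \delta(M) = 1 } \enspace.
\]
By Proposition~\ref{fact-compact}, applied on the range of $E$, the set $U$
is a compact group with identity $E$. Moreover, if a product of elements of
$E \cM E$ lies in $U$, then so does each factor.

Let $M \in N = E \, \cW E$. The closure of the set of positive powers of
$M$ contains an idempotent $E'$. We have $E' \in \cW$ and $E' = E E' E$.
Since $E$ has minimum rank, $E' = E$. So the positive powers of $\delta(M)$
come arbitrarily close to $1$, and $\delta(M) = 1$. Hence $N$ is a compact
subset of $U$ that is closed under multiplication, and is therefore a
subgroup. For the same reason,
\[
G \quad = \quad \set{ M \in U : M N M^{-1} \subseteq N }
\]
is a compact subgroup of $U$. It contains $N$ as a normal subgroup. This
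proves the first claim.

Fix a plain shape $(y_0, \dotsc, y_k)$. Multiplying the product in
Eq.~(\ref{eqn-closed}) by $E$ on both sides, we get
\begin{equation}
\label{eqn-coset}
g(y_0) \, M_1 \, g(y_1) \dotsb M_k \, g(y_k) \quad \in \quad N
\qquad \text{for all } M_1, \dotsc, M_k \in N \enspace.
\end{equation}
Taking every $M_j$ to be $E$ gives the third claim, and shows that each
$g(y_j)$ lies in $U$. Let $P_j = g(y_0) \dotsb g(y_{j-1})$, so that
$P_0 = E$ and $P_{k+1} \in N$. For $1 \le j \le k$, take $M_j = M \in N$
and all the other $M_i$ equal to $E$ in Eq.~(\ref{eqn-coset}). This gives
$P_j M P_j^{-1} P_{k+1} \in N$, and so $P_j M P_j^{-1} \in N$. Thus all of
$P_0, \dotsc, P_{k+1}$ are in $G$, and so is
$g(y_j) = P_j^{-1} P_{j+1}$. Every corner in $\Delta$ occurs in a plain
shape, so the second claim follows.

Finally, suppose that the algorithm is randomized. The $k$th block of $E$
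maps the simplex of distributions on $d$ states onto a polytope $\Pi_k$
with at most $d$ vertices. For $M \in U$, the $k$th blocks of $M$ and
$M^{-1}$ both map $\Pi_k$ into itself, and are inverse to each other on it.
They are linear, so they permute the vertices of $\Pi_k$. As $M = EME$,
these $p$ permutations determine $M$. So $U$ acts faithfully on $p$ sets of
at most $d$ points each. (For the blocks that act on row vectors this is a
right action, which we turn into a left action by taking inverses.) This
gives the fourth claim.
\end{proofof}

It remains to read off the relations of $\Gamma$ from a weighting. We do
this by comparing the two rules for a cell that have the same last child.
Relations are encoded by such $2 \times 2$ patterns also in the work of
Gray and Ru\v{s}kuc~\cite{GrayR12} on semigroups. The normalization in the
proof is the classical one for isotopies of Latin squares.

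\medskip

\begin{proofof}{Lemma~\ref{lem-hom}}
For $\tau \in T$ and $0 \le j \le 3$, let
$\pi_j(\tau) = \mu(\overline{\lb_j} \, \lt_\tau)$. Note that
$\pi_3 = \pi_0$. Suppose $\tau_i = s$. The two shapes of $\lc_{i,s}$ with
last child $\lt_\tau$ have weight $1$, and have the same last corner.
Therefore
\[
\pi_{i-1}(\tau) \; \pi_i(\tau)^{-1} \quad = \quad
\mu(\lc_{i,s} \, \lb_{i-1})^{-1} \; \mu(\lc_{i,s} \, \lb_i) \enspace.
\]
The right hand side depends only on $i$ and $s$, and we denote it by
$\gamma_i(s)$. Multiplying the equations for $i = 1, 2, 3$, we get
\[
\gamma_1(\tau_1) \, \gamma_2(\tau_2) \, \gamma_3(\tau_3) \quad = \quad 1
\qquad \text{for every } \tau \in T \enspace.
\]
Let $\alpha = \gamma_1(1)$ and $\beta = \gamma_2(1)$, and define
\[
h_1(s) = \alpha^{-1} \gamma_1(s) \enspace, \qquad
h_2(s) = \gamma_2(s) \, \beta^{-1} \enspace, \qquad
h_3(s) = \beta \, \gamma_3(s) \, \alpha \enspace.
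\]
We still have $h_1(\tau_1) \, h_2(\tau_2) \, h_3(\tau_3) = 1$ for every
$\tau \in T$. Also $h_1(1) = h_2(1) = 1$, and the triple $(1,1,1)$ gives
$h_3(1) = 1$. The triples in Eq.~(\ref{eqn-basic}) now yield
\[
h_1(s) = h_2(s^{-1})^{-1} \enspace, \qquad
h_1(s) = h_3(s^{-1})^{-1} \enspace, \qquad
h_2(s) = h_3(s^{-1})^{-1} \enspace.
\]
The first two equations imply $h_2 = h_3$, and the last two imply
$h_1 = h_2$. The common map satisfies all the relations of $(S,T)$, so it
extends to a homomorphism $h : \Gamma \to Q$.

Let $s \in A$ and $\tau = (s^{-1}, s, 1)$, so that $\lt_\tau = \lm_s$. All
the shapes of $\lc_0$ have weight $1$, and they share their first and last
corners. Hence the element
$\kappa = \pi_0(\tau) \, \mu(\overline{\lm_s} \, \lz)$ does not depend on
$s$. We obtain
\[
\rho_s \quad = \quad \pi_1(\tau) \, \pi_0(\tau)^{-1} \kappa
       \quad = \quad \gamma_1(s^{-1})^{-1} \kappa
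       \quad = \quad h(s) \, \alpha^{-1} \kappa \enspace.
\]
Setting $s = 1$ shows that $\alpha^{-1} \kappa = \rho_1$.
\end{proofof}

Theorem~\ref{thm-1} is a consequence of Theorem~\ref{thm-main}.

\begin{corollary}
\label{cor-undecidable}
Let $\mathcal{A}$ be any class of streaming algorithms with constant space
and a constant number of passes, randomized or quantum, that includes the
deterministic finite automata. It is undecidable whether a given DTD is
validated by an algorithm in $\mathcal{A}$. Furthermore, there is no
computable function $f$ such that every DTD $D$ that is validated by a
finite automaton is validated by one with at most $f(D)$ states.
\end{corollary}
\begin{proof}
Given a finite presentation and a non-empty word $w$, we compute
$D(S,T,w)$ using Proposition~\ref{fact-triangular}. By
Theorem~\ref{thm-main}, an algorithm in $\mathcal{A}$ validates this DTD if
and only if $w$ survives in a finite quotient. The first claim follows from
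Proposition~\ref{fact-slobodskoi}.

The valid documents of a DTD form a context-free language, as do the
invalid ones, and grammars for both can be computed. So we can test whether
a given finite automaton validates a given DTD, by testing two context-free
languages for emptiness. A computable bound on the number of states would
then contradict the first claim.
\end{proof}

\begin{corollary}
\label{cor-dyck}
It is undecidable whether a language $L \subseteq \dyck(2)$, given by a
visibly pushdown automaton, equals $R \cap \dyck(2)$ for some regular
language $R$.
\end{corollary}
\begin{proof}
Let $V$ be the set of valid documents of $D(S,T,w)$. By
Corollary~\ref{cor-upper} and Theorem~\ref{thm-main}, $V$ is the
intersection of $\dyck(\Sigma)$ with a regular language if and only if $w$
survives in a finite quotient.

Give the labels distinct codewords of the same length over the two opening
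parentheses of $\dyck(2)$. Let $\eta$ be the injective morphism that maps
an opening tag to its codeword, and a closing tag to the matching string of
closing parentheses. As the codewords have equal length,
$\eta(x) \in \dyck(2)$ if and only if $x \in \dyck(\Sigma)$. Let
$L = \eta(V)$. A visibly pushdown automaton for $L$ can simulate one for
$V$, by decoding each block in its finite control and using dummy stack
symbols for all but one letter of the block.

If $V = R \cap \dyck(\Sigma)$, then $L = \eta(R) \cap \dyck(2)$.
Conversely, if $L = R \cap \dyck(2)$, then
$V = \eta^{-1}(R) \cap \dyck(\Sigma)$. Morphisms and inverse morphisms
preserve regularity, so the claim follows from
Proposition~\ref{fact-slobodskoi}.
\end{proof}

\section{Quantum savings in space}
\label{sec-quantum}

Theorem~\ref{thm-main} says that quantum memory does not change
\emph{which\/} of the DTDs $D(S,T,w)$ can be validated in constant space.
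In Section~\ref{sec-exponential} we show that it can reduce the constant
exponentially. In Section~\ref{sec-unbounded} we show that, under a
promise, it can make the difference between bounded and unbounded space.

Both quantum algorithms have the same form. Let $\sigma$ be a homomorphism
from $\Gamma$ to the group of $2 \times 2$ unitary matrices, modulo phases.
The algorithm initializes a qubit to $\ket{0}$. It keeps the previous tag
and the parity of the position in a classical register, and applies
$\sigma(\lambda(y))^{-1}$ to the qubit for each corner $y$. After it reads
a document $x$ of the frame, the qubit is in the state
\begin{equation}
\label{eqn-final}
\sigma(\lambda(x))^{-1} \, \ket{0} \enspace,
\end{equation}
up to a phase. The algorithm then measures the qubit in the standard basis.

\subsection{An exponential saving}
\label{sec-exponential}

A qubit can represent a cyclic group of any order, whereas a permutation
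whose order is divisible by $2^m$ needs $2^m$ points. Repeated squaring
lets us describe such a group with few labels.

\medskip

\begin{proofof}{Theorem~\ref{thm-2}}
Let $S$ consist of the letter $1$, the letters $s_0, \dotsc, s_{m-1}$, and
their formal inverses. Besides the triples in Eq.~(\ref{eqn-basic}), let
$T$ contain $(s_i, s_i, s_{i+1}^{-1})$ for $0 \le i < m-1$, and
$(s_{m-1}, s_{m-1}, 1)$. Then $\Gamma$ is the cyclic group of order $2^m$
generated by $s_0$, and $w = s_{m-1}$ is its element of order two. The DTD
$D(S,T,w)$ has $\Order(m)$ labels.

Let $\sigma(s_0)$ be the rotation of the real plane by the angle
$\pi / 2^m$. Its $2^m$th power is $-I$, so this defines a homomorphism
modulo phases. The quantum algorithm also performs the check in
Lemma~\ref{lem-local}, and uses $\Order(\log m)$ classical bits in all.
Suppose the check succeeds. By Lemma~\ref{lem-lambda}, the state in
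Eq.~(\ref{eqn-final}) is $\ket{0}$ if the root has charge $1$. It is
$\ket{1}$ if the root has charge $w$, since $\sigma(w)$ is the rotation by
$\pi/2$. So the algorithm makes no error.

Now suppose that a randomized algorithm with $p$ passes and $d$ states
validates the DTD. As in the proof of Theorem~\ref{thm-main}, we get a
homomorphism $h : \Gamma \to Q$ with $h(w) \ne 1$, where $Q$ is a quotient
of a subgroup of $\Sym(d)^p$. Every non-trivial subgroup of $\Gamma$
contains $w$, so $h(s_0)$ has order $2^m$. A preimage of $h(s_0)$ in
$\Sym(d)^p$ has order divisible by $2^m$. This order is the least common
multiple of the lengths of its cycles. Hence some cycle has length
divisible by $2^m$, and $d \ge 2^m$.
\end{proofof}

\subsection{An unbounded saving under a promise}
\label{sec-unbounded}

By Lemma~\ref{lem-lambda}, a charged node inside a document contributes a
conjugate of its charge. Conjugates of small rotations are small, so a
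quantum algorithm can tolerate a bounded number of nodes whose charges are
small rotations. Finite groups admit no such notion of smallness. This is a
consequence of the following deep result, whose proof uses the
classification of finite simple groups. We write $[x,g]$ for the commutator
$x^{-1} g^{-1} x g$.

\begin{proposition}[Nikolov and Segal~{\cite[Theorem~1.2]{NikolovS12}}]
\label{fact-ns}
For every $r$ there is a number $f(r)$ with the following property. Let $H$
be a finite group with a generating set $\set{g_1, \dotsc, g_r}$ that is
closed under inverses. Then every element of the commutator subgroup
$[H,H]$ is a product of $f(r)$ elements of the form
$[x_1,g_1] \dotsb [x_r,g_r]$, with $x_1, \dotsc, x_r \in H$.
\end{proposition}

Each commutator $[x,g]$ is the product of a conjugate of $g^{-1}$ and the
element $g$. So there is an absolute constant $K \ge 1$ such that, in every
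finite group generated by two elements, each element of the commutator
subgroup is a product of at most $K$ conjugates of the two generators and
their inverses.

Given $\eps > 0$, fix an integer $m \ge K / \sqrt{\eps}$. Let $\Gamma$ be
the free group on two generators $a, b$, and let
\[
w \quad = \quad a^m \, b^{2m} \, a^{-m} \, b^{-2m} \enspace.
\]
Take a triangular presentation of $\Gamma$ in which $a$, $b$, and $w$ are
letters. Consider the \emph{nested\/} frame with
$A = \set{1, a, a^{-1}, b, b^{-1}, w}$, and define two sets of its
documents.
\begin{itemize}
\item In a document of $L_0$, the root has charge $1$, no node has charge
$w$, and at most $K$ nodes have a charge other than $1$.
\item In a document of $L_1$, the root has charge $w$, and all the other
nodes labelled $\lr$ have charge $1$.
\end{itemize}
These sets are disjoint. They are regular tree languages, as a tree
automaton can check the rules of the frame and count charged nodes up to
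$K+1$. By~(P2), they are closed under the insertion of plain forests. The
next theorem is the precise form of Theorem~\ref{thm-3}.

\begin{theorem}
\label{thm-promise}
A one-pass algorithm with one qubit and a classical register of constant
size accepts every document in $L_1$ with certainty, and every document in
$L_0$ with probability at most $\eps$. No randomized streaming algorithm
with constant space and a constant number of passes separates $L_0$ and
$L_1$.
\end{theorem}
\begin{proof}
Let $\mathsf{X}, \mathsf{Z}$ be the Pauli matrices, and let
$\theta = \pi/(4m)$. Define
$\sigma(a) = \exp(\mathrm{i} \theta \mathsf{X})$ and
$\sigma(b) = \exp(\mathrm{i} \theta \mathsf{Z})$. Then
$\sigma(b^{2m}) = \mathrm{i} \mathsf{Z}$. Since $\mathsf{X}$ and
$\mathsf{Z}$ anticommute,
\[
\sigma(w) \quad = \quad
\exp(\mathrm{i} \pi \mathsf{X}/4) \; \mathsf{Z} \,
\exp(-\mathrm{i} \pi \mathsf{X}/4) \, \mathsf{Z}
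\quad = \quad \exp(\mathrm{i} \pi \mathsf{X}/2)
\quad = \quad \mathrm{i} \mathsf{X} \enspace.
\]
The algorithm accepts if the outcome of its measurement is $1$. For
$x \in L_1$, Lemma~\ref{lem-lambda} gives $\lambda(x) = w$, so it accepts
with certainty. For $x \in L_0$, the matrix $\sigma(\lambda(x))$ is a
product of at most $K$ conjugates of $\sigma(a)^{\pm 1}$ and
$\sigma(b)^{\pm 1}$. Each factor is within $\theta$ of the identity in
operator norm, so the product and its inverse are within $K\theta$ of the
identity. The algorithm accepts with probability at most
$(K\theta)^2 \le \eps$.

Suppose that a randomized algorithm with constant space and a constant
number of passes separates $L_0$ and $L_1$. Let $\mu : \Delta \to Q$ be the
weighting given by Lemma~\ref{lem-extract}, so that $Q$ is finite. Let $h$
be the homomorphism given by Lemma~\ref{lem-hom}. We claim that by burying
a charged node in a suitable forest, we can conjugate its weight at will.

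\begin{lemma}
\label{lem-conjugate}
Let $s \in A$ be a letter other than $1$, and let $q$ be a conjugate of
$h(s)$ in $Q$. There is a forest of weight $q$ in which one node has charge
$s$, and all the other nodes labelled $\lr$ have charge $1$.
\end{lemma}

We prove this below. The finite group $H = h(\Gamma)$ is generated by
$h(a)$ and $h(b)$, and $h(w) \in [H,H]$. So $h(w) = q_1 \dotsb q_k$, where
$k \le K$ and each $q_j$ is a conjugate of $h(s)$ for some
$s \in \set{a, a^{-1}, b, b^{-1}}$. Let $x_j$ be a forest of weight $q_j$
given by Lemma~\ref{lem-conjugate}. Consider the document whose root has
charge $1$, whose first box contains $x_1 \dotsb x_k$, and whose other two
boxes are empty. It lies in $L_0$, and its interior has weight
\[
q_1 \dotsb q_k \; \rho_1 \quad = \quad h(w) \, \rho_1
\quad = \quad \rho_w \enspace.
\]
The document whose root has charge $w$ and three empty boxes lies in $L_1$,
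and its interior also has weight $\rho_w$. This contradicts
Lemma~\ref{lem-extract}.
\end{proof}

\begin{proofof}{Lemma~\ref{lem-conjugate}}
Let $C \subseteq Q$ be the set of weights of forests of the stated kind.
Let $u = \mu(\lr \lb_1)$ and $v = \mu(\overline{\lz} \, \overline{\lr})$.
In the nested frame, the shape of a node of charge $1$ is plain, so
$u \rho_1 v = 1$. A node of charge $s$ with empty boxes therefore has
weight $u \rho_s v = u \, h(s) \, u^{-1}$. So $C$ contains a conjugate of
$h(s)$.

Let $(y_0, \dotsc, y_k)$ be a plain shape, and let
$P_j = \mu(y_0 \dotsb y_{j-1})$, so that $P_0 = P_{k+1} = 1$. For
$1 \le j \le k$, place a forest of weight $q' \in C$ in the $j$th box of a
node of this shape, and leave the other boxes empty. The result is a forest
of the same kind, and its weight is $P_j \, q' P_j^{-1}$. Since
$\mu(y_j) = P_j^{-1} P_{j+1}$, the elements $P_j$ of all the plain shapes
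generate $Q$. As $Q$ is finite, each of its elements is a product of these
generators, without inverses. Hence $C$ is closed under conjugation.
\end{proofof}

\section{Concluding remarks}
\label{sec-final}

We have shown that the DTDs that can be validated in constant space admit
no effective description. The difficulty is present in a very simple
setting. In our DTDs, a single label below the root is all that cannot be
checked locally, and a counter for the depth is enough to find it. Whether
the counter can be replaced by finite memory is nevertheless as hard to
decide as the word problem for finite groups. Randomness, quantum memory,
non-uniformity, and a constant number of additional passes leave the answer
unchanged.

The proof associates a compact group with an algorithm, and the nature of
this group also accounts for the quantum savings in
Section~\ref{sec-quantum}. The unbounded saving in Theorem~\ref{thm-3}
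relies on a promise. We do not know whether there is a DTD, or a regular
tree language, that can be validated on \emph{all\/} documents with
constant quantum space but not with constant classical space.

Our use of the Ramsey Theorem and of compactness gives no useful rate at
which the space must grow. It would be interesting to know whether one can
decide if a DTD can be validated with polylogarithmic space. Another open
question is whether some fixed schema can be validated with
polylogarithmically many qubits, while requiring polynomially many
classical bits. A quantitative version of Lemma~\ref{lem-extract}, in terms
of approximate representations by unitary matrices and by permutations, may
be a route to both questions.

\end{document}
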